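\documentclass[12pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}
\DeclareMathOperator{\per}{per}
\newcommand{\HH}{\mathbf{H}^2}
\newcommand{\ZZ}{\mathbf{Z}}
\title[Splitting epimorphisms of large distance]
{Splitting epimorphisms of large distance and the \\ Grigorchuk--Kurchanov Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 20F05; Secondary: 20E05, 20F65, 57M07, 57K20}
\keywords{splitting homomorphism, Hempel distance, Nielsen equivalence,
Grigorchuk--Kurchanov Conjecture, pseudo-Anosov homeomorphism}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}

\begin{document}

\begin{abstract}
In its algebraic form the Poincar\'e Conjecture says that the surface group of genus
$n$ maps onto the product $F_n\times F_n$ of free groups in essentially one way.
Grigorchuk and Kurchanov conjectured the same for the free group $F_{2n}$. We define a
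distance for such maps, modelled on the Hempel distance of a Heegaard splitting, and
construct epimorphisms $F_k\to F_2\times F_2$ of arbitrarily large distance for every
$k\geq 4$. Thus large distance, which forces a 3-manifold to be hyperbolic, does not
even force the associated group to be non-trivial, and the conjecture fails in its first
case, $n=2$. The main step is a theorem on the minimal generating sets of closed surface
groups.
\end{abstract}

\maketitle

\section{Introduction}

Let $F_n$ be the free group of rank $n$ and $\Sigma_n$ the closed, orientable surface of
genus $n$. A Heegaard splitting of a closed, orientable 3-manifold $M$ determines a
{\it splitting homomorphism}
$\varphi=\varphi_1\times\varphi_2:\pi_1(\Sigma_n)\to F_n\times F_n$. Both coordinates are
onto, and $\pi_1(M)$ is the quotient of $\pi_1(\Sigma_n)$ by the product of their kernels.
This quotient is trivial exactly when $\varphi$ is onto. Stallings \cite{St1} and Jaco
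\cite{Ja} used these maps to turn the Poincar\'e Conjecture into algebra, and Myers
\cite{My} did the same for the Geometrization Conjecture. Call two epimorphisms
{\it equivalent} if they differ by automorphisms of the domain and the range. With
Waldhausen's theorem \cite{Wa} and Perelman's work \cite{MT} one obtains the following.
(See \cite[Chapter 14]{He1}, and \cite{KV1,KV2} for recent algebraic work on these maps.)

\begin{thm}[Stallings--Jaco--Waldhausen--Perelman] Any two epimorphisms
$\pi_1(\Sigma_n)\to F_n\times F_n$ are equivalent. \hfill\qedsymbol \end{thm}

Geometrization also shows how far a splitting homomorphism can be from being onto.
Hempel \cite{He2} defined the distance of a Heegaard splitting to be the distance, in the
curve complex, between the sets of simple closed curves lying in the two kernels. If it is
at least three, then $M$ is hyperbolic.

It is natural to ask how much of this survives when a disk is removed from $\Sigma_n$, so
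that the surface group is replaced by $F_{2n}$. Grigorchuk and Kurchanov \cite{GK}
conjectured that Theorem 1.1 does: for $n\geq2$ every epimorphism
$F_{2n}\to F_n\times F_n$ should be equivalent to the {\it standard} one
$F_n*F_n\to F_n\times F_n$. Their conjecture implies that of Andrews and Curtis \cite{AC}.
Pairs of epimorphisms between free groups had been related to Andrews--Curtis moves
earlier by Craggs \cite{Cr}.

In this setting proper free factors take the place of complements of curves. Let
$\varphi=\varphi_1\times\varphi_2:F_k\to F_n\times F_n$, where $k>n\geq2$. Define its
{\it distance} $d(\varphi)$ to be the least $d\geq1$ for which there are proper free
factors $U_1,\dots,U_d$ of $F_k$ such that
\[ \ker\varphi_1\cap U_1,\quad U_1\cap U_2,\quad\dots,\quad U_{d-1}\cap U_d,\quad
U_d\cap\ker\varphi_2 \]
are all non-trivial. The standard epimorphism has distance one. Our main result says that,
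in contrast with the surface case, surjectivity puts no bound on the distance.

\begin{thm} For every $k\geq4$ there are epimorphisms $F_k\to F_2\times F_2$ of
arbitrarily large distance. \end{thm}

\begin{cor} For every $k\geq4$ there are infinitely many inequivalent epimorphisms
$\varphi_1\times\varphi_2:F_k\to F_2\times F_2$ such that each proper free factor of $F_k$
is mapped injectively by $\varphi_1$ or by $\varphi_2$. In particular:
\begin{enumerate}
\item the Grigorchuk--Kurchanov Conjecture is false for $n=2$;
\item for every $k\geq4$ the group $F_2\times F_2$ has infinitely many Nielsen classes of
generating $k$-tuples in which no tuple has a trivial entry.
\end{enumerate} \end{cor}

The construction is special to rank two, and we make no claim about $F_n\times F_n$ for
$n\geq3$. The examples with $k=4$ give balanced two-generator presentations of the trivial
group. We do not know whether these are Andrews--Curtis trivial.

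To build the examples we regard $F_k$ as the fundamental group of a non-orientable surface
with one boundary component. The map $\varphi_2$ kills the boundary, and $\varphi_1$ sends it
to the relator of the Baumslag--Solitar group $\langle t,b\mid t^{-1}b^3t=b^5\rangle$. By an
argument of Miller and Schupp \cite{MS}, surjectivity is then a purely homological
condition. So $\varphi_2$ can be changed by any homologically trivial homeomorphism of the
closed surface. As in Hempel's construction of Heegaard splittings of large distance
\cite{He2}, we use high powers of a pseudo-Anosov homeomorphism.

The difficulty is that most free factors of $F_k$ do not come from subsurfaces. The next
result, which may be of independent interest, deals with this. Say that an element of a
hyperbolic surface group {\it $R$-follows} a geodesic lamination if its axis contains a
segment of length $R$ lying within distance $1$ of a leaf.

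\begin{thm} Let $S$ be a closed hyperbolic surface, orientable or not, and let
$k=2-\chi(S)$. Let $\lambda^+$ and $\lambda^-$ be the invariant laminations of a
pseudo-Anosov homeomorphism of $S$. There is a number $R$ with the following property. If
$\rho:F_k\to\pi_1(S)$ is an epimorphism and $U$ is a proper free factor of $F_k$, then
$\rho(U)$ does not contain both an element which $R$-follows $\lambda^+$ and an element which
$R$-follows $\lambda^-$. \end{thm}

Statements of this kind for laminations of free groups come from Whitehead's cut vertex
lemma \cite{St2} and train track theory \cite{BFH}. The generating sets of closed surface
groups were classified up to Nielsen equivalence by Zieschang \cite{Zi} and Louder
\cite{Lo}, but we do not use that classification. The proof of Theorem 1.4 is a folding
argument in the spirit of Kapovich and Weidmann \cite{KW}, carried out with convex hulls.

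Section 2 contains the facts about laminations and convex sets which we need. Section 3
contains the algebra, including an explicit starting example. Theorem 1.4 is proved in
Section 4, and Theorem 1.2 and Corollary 1.3 in Section 5.

\section{Laminations and convex sets}

Let $S$ be a closed hyperbolic surface, and regard $\Gamma=\pi_1(S)$ as a group of
isometries of $\HH$. We use one symbol for a geodesic lamination on $S$ and its preimage in
$\HH$, and one symbol for a homeomorphism of $S$ and an automorphism of $\Gamma$ which it
induces. If $S$ is non-orientable, a homeomorphism is {\it pseudo-Anosov} when its
orientation preserving lift to the orientable double cover is. This lift commutes with the
covering translation, so its laminations descend to $S$. We refer to \cite{CB,FLP} for the
theory.

A set $\mathcal N\subset\Gamma-\{1\}$ {\it crosses} a lamination $\lambda$ if, for some
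$\theta>0$, the axis of each of its elements meets a leaf of $\lambda$ at an angle of at
least $\theta$. Equivalently, there is a compact set of geodesics of $\HH$, each meeting
$\lambda$ transversely, which contains a translate of each of these axes.

\begin{lem} Let $\psi$ be pseudo-Anosov, with attracting lamination $\lambda^+$ and
repelling lamination $\lambda^-$.
\begin{enumerate}
\item $\Gamma-\{1\}$ is the union of a set which crosses $\lambda^+$ and a set which crosses
$\lambda^-$.
\item If $\mathcal N$ crosses $\lambda^{\mp}$ and $R>0$, then for all large $m$ every element
of $\psi^{\pm m}(\mathcal N)$ $R$-follows $\lambda^{\pm}$.
\item If $H$ is a finitely generated subgroup of infinite index in $\Gamma$, $y\in\HH$, and
$D>0$, then there is a bound on the lengths of the segments of leaves of $\lambda^\pm$ which
lie within distance $D$ of $Hy$.
\end{enumerate} \end{lem}

\begin{proof} These facts are standard, and we recall the reasons. Every geodesic meets
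$\lambda^+$ or $\lambda^-$ transversely, so (1) follows from the compactness of the unit
tangent bundle of $S$.

The leaves corresponding to non-singular periodic points of $\psi$ are dense in $\lambda^-$.
For each such leaf $\ell$, a lift $\Psi$ of a positive power of $\psi$ has exactly four fixed
points at infinity. Two are repelling and are the ends of $\ell$. Two are attracting and are
the ends of a leaf $\ell'$ of $\lambda^+$. (See \cite[Theorem 5.5]{CB}.) Under iteration of
$\Psi$ the geodesics which cross $\ell$ converge to $\ell'$, locally uniformly. Finitely many
such $\ell$ suffice for a compact set of geodesics transverse to $\lambda^-$. This gives (2)
for the large multiples of some exponent. Applying the finitely many smaller powers of $\psi$,
which preserve $\lambda^+$, gives it for all large $m$. The other choice of signs is symmetric.

For (3) we argue as in \cite{SS}. If there is no bound, then in the limit a whole leaf lies
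within $D$ of $Hy$, and so lies in the convex hull of the limit set of $H$. Passing to a
subgroup of index at most two, we may assume that $H$ preserves orientation. By Scott's theorem
\cite{Sc} the convex core of $\HH/H$ embeds in a finite orientable cover of $S$, as a closed
geodesic or a proper subsurface with geodesic boundary. A power of $\psi$ lifts to a
pseudo-Anosov homeomorphism of this cover. So every leaf there meets every closed geodesic
transversely, a contradiction. \end{proof}

By a {\it multicurve} we mean a non-empty union of disjoint, two-sided, simple closed
geodesics.

\begin{lem} Let $\gamma$ be a multicurve. Suppose $\Gamma$ acts on a simplicial tree so that
the fundamental group of each component of $S-\gamma$ acts freely. Then the set of non-trivial
elliptic elements crosses $\gamma$. \end{lem}

\begin{proof} Let $f$ be an equivariant, coarsely Lipschitz map from $\HH$ to the tree. Call
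the closures of the components of $\HH-\gamma$ regions. The stabilizer of a region acts
cocompactly on it and freely on the tree. So $f$ is a quasi-isometric embedding on the
$1$-neighborhood of each region, with uniform constants. There is an $r$ such that a path in
the tree is a quasi-geodesic as soon as all its subpaths of parameter length $r$ are
quasi-geodesics with these constants. Choose $\theta$ so that a geodesic meeting a leaf of
$\gamma$ at an angle less than $\theta$ stays within $1$ of that leaf for a distance $r$ on
either side. If the axis of $g$ makes no angle of $\theta$ or more with $\gamma$, then each of
its segments of length $r$ lies within $1$ of a region. So $f$ maps the axis to a
quasi-geodesic, and $g$ is not elliptic. \end{proof}

\begin{lem} Suppose $S$ is non-orientable, $\chi(S)\leq-2$, and $\mathcal N$ crosses a
multicurve $\gamma$. Then there is a pseudo-Anosov homeomorphism which acts trivially on
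$H_1(S;\ZZ)$ and both of whose laminations are crossed by $\mathcal N$. \end{lem}

\begin{proof} The surface $S$ has a pseudo-Anosov homeomorphism $f$ \cite{Pe,Str}. Let $c$ be a
curve which cuts $S$ into two non-orientable surfaces of negative Euler characteristic. For large
$j$ the preimages of $c$ and $f^j(c)$ fill the orientable double cover. The Dehn twists about $c$
and $f^j(c)$ act trivially on homology, and their lifts generate an infinite group which
preserves no multicurve. By Ivanov's theorem \cite[Corollary 7.14]{Iv} such a group contains a
pseudo-Anosov class. So $S$ has a homologically trivial pseudo-Anosov homeomorphism $\psi_0$,
with laminations $\lambda_0^\pm$.

Let $\tau$ be a product of Dehn twists, one about each component of $\gamma$. Both
$\lambda_0^\pm$ meet every component transversely. So each leaf of $\gamma$ is a limit of leaves
of $\tau^j(\lambda_0^+)$, and of $\tau^j(\lambda_0^-)$, as $j\to\infty$. Hence $\mathcal N$
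crosses both of these laminations for large $j$, and we take $\tau^j\psi_0\tau^{-j}$. \end{proof}

Let $H$ be a finitely generated subgroup of infinite index in $\Gamma$, and let $C\subset\HH$ be
a closed, convex, $H$-invariant set with $C/H$ compact. Write $\per(C/H)$ for the length of the
boundary of $C/H$. If $C$ has empty interior this means twice the length of $C/H$. The
{\it hull} of a set is its closed convex hull.

\begin{lem} For fixed $H$ the number $\per(C/H)$ is monotone in $C$. Suppose $C$ is the hull of
a connected set $X$ which is the union of the $H$-translates of finitely many closed convex sets
$X_i$, where $X_i$ is invariant and cocompact under $H_i\leq H$. Then
$\per(C/H)\leq\sum\per(X_i/H_i)$. In particular, adjoining the orbit of a point at distance $d$
from $C$ and taking the hull increases the perimeter by at most $2d$. \end{lem}

\begin{proof} The limit set of $H$ has measure zero, so almost every geodesic which meets $C$
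meets it in a compact segment. By Crofton's formula \cite{Sa}, $\per(C/H)$ is therefore the
measure of the set of $H$-orbits of geodesics which meet $C$, for a suitable invariant measure.
Monotonicity follows. A geodesic which misses $X$ has $X$ on one side, and so can meet $C$ only
as a supporting line. Supporting lines form a null set, and the inequality follows. For the last
statement adjoin a segment of length $d$. \end{proof}

\section{Some algebraic computations}

\begin{lem} The distance of a homomorphism $F_k\to F_n\times F_n$, $k>n\geq 2$, is finite, and
equivalent epimorphisms have the same distance. \end{lem}

\begin{proof} By Nielsen reduction \cite[Chapter I]{LS} each of the two kernels contains an
element of a basis of $F_k$. Any two bases are joined by a sequence of elementary Nielsen moves,
so that consecutive bases have an element in common. As $k\geq3$, two elements of one basis lie
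in a proper free factor. Thus the distance is finite. It is invariant because an automorphism of
$F_n\times F_n$ preserves or interchanges the two factors. \end{proof}

Let $A$ be the free group on $t,b$, let $B$ be the free group on $c,d$, and let
\[ Q=\langle t,b\mid t^{-1}b^3t=b^5\rangle . \]
The proof of the next lemma is the one Miller and Schupp \cite{MS} gave for the relator
$t^{-1}b^nt\,b^{-n-1}$.

\begin{lem}[after Miller--Schupp] Every perfect quotient of $Q$ is trivial. \end{lem}

\begin{proof} Let $G$ be a perfect quotient, and put $b_i=t^{-i}bt^i\in G$. The quotient of $G$ by
the normal closure of $b$ is cyclic, hence trivial. So $t$ is a word in the $b_i$ with
$|i|\leq j$, for some $j\geq1$. Let $N=15^j$. Since $b_{i+1}^3=b_i^5$, the element $b^N$ is a
power of each of these $b_i$, and so it commutes with $t$. But $t^{-1}b^Nt=b^{5N/3}$. Thus $b$
has finite order. The conjugate elements $b^3$ and $b^5$ have the same order, so the order of $b$
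is prime to $15$. Hence $t$ normalizes $\langle b\rangle=\langle b^3\rangle=\langle b^5\rangle$,
and $G$ is solvable. Being perfect, it is trivial. \end{proof}

We now give the starting example. Let $F_4$ have basis $e_1,e_2,e_3,s$. The elements
\[ y_1=e_1s^{-1},\quad y_2=se_1e_2,\quad y_3=(e_1e_2)^{-1}e_3^{-1}(e_1e_2),\quad
y_4=(e_1e_2)^{-1} \]
form another basis, and
\begin{equation}\label{eq:x}
x:=y_1^2y_2^2y_3^2y_4^2=e_1\,(s^{-1}e_1^2e_2s)\,(e_2e_3^2)^{-1}\,e_1^{-1}.
\end{equation}
So $\Gamma_4=F_4/\langle\langle x\rangle\rangle$ is the fundamental group of $S_4$, the connected
sum of four projective planes. Define $\alpha:F_4\to A$ and $\beta:F_4\to B$ by the table
\[ \begin{array}{c|cccc}
 & e_1 & e_2 & e_3 & s\\ \hline
\alpha & b^{-4}tb^2 & t & b^{-2}tb & b^{-4}\\
\beta & c & 1 & d^{-1}cd & d
\end{array} \]

\begin{lem} The maps $\alpha$ and $\beta$ have the following properties.
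\begin{enumerate}
\item Both are onto, and $\alpha\times\beta$ induces an isomorphism on first homology.
\item $\alpha(x)$ is conjugate to $t^{-1}b^3tb^{-5}$, and $\beta(x)=1$. Thus there are induced
maps $\bar\alpha:\Gamma_4\to Q$ and $\bar\beta:\Gamma_4\to B$.
\item The groups $\beta(\langle y_1,y_2\rangle)$ and $\beta(\langle y_3,y_4\rangle)$ are
non-abelian.
\item There is a two-sided simple closed curve $\gamma_0$ in $S_4$ such that
$\pi_1(S_4-\gamma_0)$ acts freely, by way of $\bar\alpha$, on the Bass--Serre tree of $Q$.
\end{enumerate} \end{lem}

\begin{proof} (1) Clearly $\beta$ is onto. The image of $\alpha$ contains $t$ and
$\alpha(s^{-1}e_1)=tb^2$, hence $b^2$, hence $b^2\alpha(e_3)=tb$, hence $b$. In homology, with
coordinates $(t,b,c,d)$, the generators go to $(1,-2,1,0)$, $(1,0,0,0)$, $(1,-1,1,0)$, and
$(0,-4,0,1)$. These form a basis of $\ZZ^4$.

(2) We have
\[ \alpha(s^{-1}e_1^2e_2s)=(tb^{-2}t)\,b^2tb^{-4},\qquad
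\alpha(e_2e_3^2)=(tb^{-2}t)\,b^{-1}tb. \]
By \eqref{eq:x}, $\alpha(x)$ is conjugate to $b^2tb^{-5}t^{-1}b$, and so to $t^{-1}b^3tb^{-5}$.
Under $\beta$ both words go to $d^{-1}c^2d$.

(3) The two groups are $\langle cd^{-1},dc\rangle$ and $\langle c,d^{-1}cd\rangle$.

(4) Take two projective planes, each with two holes. Give the first the fundamental group
$\langle e_1,e_2\rangle$ and boundary curves $e_2$ and $e_1^2e_2$. Give the second the group
$\langle e_2,e_3\rangle$ and boundary curves $e_2$ and $e_2e_3^2$. Glue them along $e_2$, and
then identify the two remaining boundary curves to a single curve $\gamma_0$. By \eqref{eq:x} the
resulting closed surface has fundamental group $\Gamma_4$, so we may identify it with $S_4$. Then
$\pi_1(S_4-\gamma_0)$ is the free group on $e_1,e_2,e_3$.

Write $\alpha(e_i)=b^{u_i}tb^{v_i}$. The $u_i$ are $-4,0,-2$, which are distinct modulo $3$. The
$v_i$ are $2,0,1$, which are distinct modulo $5$. So the image of a non-trivial cyclically reduced
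word in the $e_i$, read cyclically, has no subword $t^{-1}b^{3j}t$ or $tb^{5j}t^{-1}$. By
Britton's lemma \cite[Chapter IV]{LS} it acts hyperbolically on the tree. \end{proof}

\section{Free factors and closed surface groups}

In this section $S$, $k$, $\rho$, and $U$ are as in Theorem 1.4. We write $F=F_k$ and
$\Gamma=\pi_1(S)$, and let $F$ act on $\HH$ by way of $\rho$. No constant below depends on $\rho$
or $U$.

\begin{lem} If $W$ is a proper free factor of $F$, then $\rho$ is injective on $W$, and $\rho(W)$
has infinite index. \end{lem}

\begin{proof} Homology with $\ZZ/2$ coefficients shows that every subgroup of finite index in
$\Gamma$ needs at least $k$ generators. So $\rho(W)$ has infinite index and is free. If its rank
were less than that of $W$, then $\Gamma$ would have fewer than $k$ generators. So the ranks agree,
and $\rho|_W$ is injective because free groups of finite rank are Hopfian. \end{proof}

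Fix a number $L$ so large that a geodesic which passes within $2$ of both ends of a segment of
length $2L$ passes within $1$ of its midpoint. Let $T$ be the Bass--Serre tree of a decomposition
$F=W_1*W_2$ with $W_i\neq1$, or of an HNN decomposition $F=W*\ZZ$ over the trivial group. Thus $F$
permutes the edges of $T$ freely and transitively. A {\it system of gates} on $T$ is an equivariant
choice, for each edge $e$, of a geodesic segment $\sigma_e\subset\HH$ of length $2L$, subject to
the following condition.
\begin{itemize}
\item[(G)] If $g$ is conjugate into $U$ and has an axis in $T$ containing $e$, then the axis of
$\rho(g)$ passes within $2$ of both ends of $\sigma_e$.
\end{itemize}
Gated trees exist. Indeed, write $F=W*\ZZ$ with $U\leq W$; then (G) is vacuous.

Let $m_e$ be the midpoint of $\sigma_e$. For a vertex $v$ with stabilizer $F_v$, let $C_v$ be the
hull of the points $m_e$, where $e$ runs over the edges at $v$. By Lemma 4.1, $F_v$ acts freely and
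cocompactly on $C_v$. Let $Y$ be the disjoint union of the spaces $Y_v=C_v/F_v$, one for each orbit
of vertices. The $m_e$ give at most two {\it marked points} in $Y$, and the boundary of $Y$ is
geodesic away from them. Since $\chi(Y)=2-k$, the Gauss--Bonnet formula shows that the area of $Y$
is at most $2\pi k$.

Form a space $Z$ from the disjoint union of all the $C_v$ by attaching, for each edge $e$, an
interval which joins the copies of $m_e$ at the two ends of $e$. Map this interval to the point
$m_e$. This gives an equivariant map $Z\to\HH$.

Each non-trivial $g$ which is conjugate into $U$ has a $g$-invariant {\it track} in $Z$. If $g$
fixes a vertex $v$, its track is the axis of $\rho(g)$, which lies in $C_v$. Otherwise its track
consists of the intervals for the edges on the axis of $g$ in $T$, together with the segments
$[m_e,m_{e'}]\subset C_v$ for consecutive edges $e$, $e'$ of this axis meeting at $v$. By (G), the
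choice of $L$, and convexity, the image of the track lies within $1$ of the axis of $\rho(g)$.

\begin{lem} There are a number $D$, depending only on $S$ and $L$, and a gated tree for which each
component of $Y$ has diameter at most $D$. \end{lem}

\begin{proof} We show that if some $Y_v$ has diameter greater than a suitable $D$, then there is
another gated tree whose space $Y'$ has $\per(Y')\leq\per(Y)-1$. This can happen only finitely many
times, so the lemma will follow.

Choose $0<\epsilon\leq1$ so that every non-trivial element of $\Gamma$ moves every point at least
$\epsilon$, and put $w=\epsilon/10$. Let $M\geq L$ be a large number, to be specified in Step 3 in
terms of $\epsilon$ and $L$.

\smallskip
{\it Step 1. A long thin strip.} Take a shortest path in $Y_v$ of length greater than $D$, and lift
it to a segment $\delta\subset C_v$. Consider subsegments of $\delta$ of length $2M$ which are at
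distance at least $3$ from each other and from the ends of $\delta$. The $1$-neighborhoods of their
images in $Y_v$ are disjoint. Let $a_0$ be the area of an isosceles triangle of base $2w$ and height
$w$. If $D$ is large enough, then one of these neighborhoods has area less than $a_0$ and contains no
marked point. Let $I$ be the corresponding subsegment. Let $\Sigma$ be the {\it strip} of points of
$C_v$ whose orthogonal projection to the line containing $\delta$ lies in $I$.

Every point of $\Sigma$ is within $w$ of $I$. Otherwise, by convexity, $C_v$ would contain such a
triangle with its base on $\delta$ and centered at a point of $I$. This triangle would embed in the
chosen neighborhood, which is impossible. In particular $\Sigma$ contains no point $m_e$ with $e$ at
$v$.

The strip is also disjoint from its other $F_v$-translates. For suppose $z$ and $gz$ lie in $\Sigma$,
with projections $y$ and $y'$. Then $d(gy,y')\leq2w$. Since $\delta$ projects to a shortest path,
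$d(y,y')\leq2w$. So $g$ moves $y$ at most $4w$, and $g=1$.

\smallskip
{\it Step 2. A new gated tree.} The $F$-translates of $\Sigma$ are disjoint subsets of $Z$, and each
separates $Z$ into two parts. Let $T'$ be the dual tree. The group $F$ permutes its edges freely and
transitively. Since $C_v$ is the hull of the points $m_e$, there are such points on both sides of
$\Sigma$. Beyond each of them lie further translates of $\Sigma$. So $T'$ has no vertex of valence
one, and it is a Bass--Serre tree of the required kind. Assign to the edge $\Sigma$ the middle
subsegment of $I$ of length $2L$, and extend equivariantly.

To check (G), let $g$ be conjugate into $U$, and suppose $\Sigma$ lies on its axis in $T'$. The track
of $g$ is connected and $g$-invariant, so it passes from one side of $\Sigma$ to the other. The
endpoints of its geodesic pieces are not in $\Sigma$, so one piece runs the full length of $\Sigma$.
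This piece passes within $w$ of every point of $I$. So the axis of $\rho(g)$ passes within
$1+w\leq2$ of every point of $I$. This proves (G).

\smallskip
{\it Step 3. The perimeter drops.} Remove from $Z$ the translates of the part of $\Sigma$ which
projects to the interior of $I$. The remaining components correspond to the vertices $u$ of $T'$. Let
$E_u$ be the hull of the image in $\HH$ of the component corresponding to $u$. This image is a
connected union of convex pieces of the sets $C_v$. Removing the strip from $Y$ deletes two boundary
arcs, each of length at least $2M$, and creates two of length at most $2w$. So Lemma 2.4 gives
\begin{equation}\label{eq:per}
\sum\per(E_u/F_u)\leq\per(Y)-4M+4w,
\end{equation}
where the sum is over the orbits of vertices of $T'$.

The half-edges of $T'$ fall into two orbits, which we call positive and negative. A half-edge $h$ at
$u$ determines a translate of $I$. Let $m_h$ be the midpoint of this translate, and let $a_h$ be its
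endpoint on the side of $u$. Then $a_h\in E_u$ and $d(m_h,a_h)=M$. Let $E_u^+$ be the hull of $E_u$
and the points $m_h$ for the positive half-edges at $u$, and define $E_u^-$ similarly. By Lemma 2.4,
replacing the $E_u$ by the $E_u^+$, or by the $E_u^-$, adds at most $2M$ to the sum in
\eqref{eq:per}.

Suppose that $d(m_h,E_u^-)\leq M-1$ for a positive half-edge $h$ at $u$. Starting with the sets
$E_u^-$, adjoin the orbit of $m_h$ and take hulls. The resulting sets contain the convex sets which
define $Y'$. Hence
\[ \per(Y')\leq\per(Y)-4M+4w+2M+2(M-1)\leq\per(Y)-1, \]
as required. The same holds with the signs exchanged. So we may assume that
\begin{equation}\label{eq:far}
d(m_h,E_u^{\mp})>M-1\quad\text{for every half-edge $h$ of sign $\pm$ at $u$.}
\end{equation}
We show that this is impossible when $M$ is large.

We claim that if $h\neq h'$ are half-edges at $u$, then $[m_h,m_{h'}]$ passes within $\kappa$ of
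$a_h$, where $\kappa$ depends only on $\epsilon$. Say $h$ is positive. Let $f$ be the point of $E_u^-$
nearest to $m_h$. For every other point $z\in E_u^-$ the angle at $f$ between $m_h$ and $z$ is at
least $\pi/2$. So $[m_h,z]$ passes within a universal distance of $f$. Take $z=a_h$. Since
$d(m_h,a_h)=M$, \eqref{eq:far} gives a universal bound on $d(f,a_h)$. If $h'$ is negative, then
taking $z=m_{h'}$ proves the claim.

If $h'$ is positive, then $h'=gh$ with $1\neq g\in F_u$. The point of $E_u^-$ nearest to $m_{h'}$ is
$gf$, and $d(f,gf)\geq\epsilon$ by Lemma 4.1. A geodesic segment in $\HH$ whose endpoints have
projections to a convex set at least $\epsilon$ apart passes within a bounded distance of those
projections, with a bound depending only on $\epsilon$. This proves the claim.

Now take a line in $T'$, and join the midpoints of the gates of consecutive edges by geodesic
segments. By the claim, the two segments at each midpoint pass within $\kappa$ of the two opposite
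ends of the corresponding translate of $I$. So the segments have length at least $M-\kappa$, and the
angles between them tend to $\pi$ as $M\to\infty$. We fix $M$ so large that every such broken geodesic
is a quasi-geodesic. Then no element which is hyperbolic on $T'$ lies in $\ker\rho$. By Lemma 4.1 no
non-trivial elliptic element does either. So $\rho$ is an isomorphism. This is absurd, because
$\Gamma$ is not free. \end{proof}

\begin{proof}[Proof of Theorem 1.4] The laminations $\lambda^+$ and $\lambda^-$ have no leaf in common.
By compactness we can choose $L$ so large that no segment of length $2L$ has both its ends within $3$
of one leaf of $\lambda^+$ and both its ends within $3$ of one leaf of $\lambda^-$. Take $D$ and a gated
tree $T$ as in Lemma 4.2.

For $y\in C_v$, the set $C_v$ lies within $D$ of the orbit $F_vy$, and $\rho(F_v)$ is generated by
elements which move $y$ at most $2D+1$. After translating $y$ into a fixed compact fundamental domain
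for $\Gamma$, this leaves finitely many possibilities for $\rho(F_v)$. By Lemma 4.1 only subgroups of
infinite index occur. So by Lemma 2.1(3) there is an $R_0$, independent of $\rho$ and $U$, such that no
segment of length $R_0$ in a leaf of $\lambda^\pm$ lies within $2$ of a set $C_v$. Put
$R=R_0+2L+2$.

Suppose $g\in U$ and $\rho(g)$ $R$-follows $\lambda^+$. Let $J$ be a segment of length $R$ on the axis of
$\rho(g)$ which lies within $1$ of a leaf $\ell$. Let $J_0$ be obtained by removing a length $L$ from each
end of $J$. We claim that $g$ has an axis in $T$, with an edge $e$ such that the projection of $m_e$ to
the axis of $\rho(g)$ lies in $J_0$.

If not, then a single geodesic piece of the track of $g$ projects onto a set containing $J_0$. So $J_0$
lies within $1$ of some $C_v$. Then a segment of $\ell$ of length $R_0$ lies within $2$ of $C_v$, contrary
to the choice of $R_0$. This proves the claim.

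The ends of $\sigma_e$ project into $J$, so by (G) they are within $3$ of $\ell$. All gates are translates
of $\sigma_e$. Thus every gate has both its ends within $3$ of a leaf of $\lambda^+$. If an element of
$\rho(U)$ $R$-followed $\lambda^-$, then the same would be true for $\lambda^-$. This contradicts the choice
of $L$. \end{proof}

\section{Epimorphisms of large distance}

Fix $k\geq4$. Let $F_k$ have basis $z_1,\dots,z_k$, and put $x_k=z_1^2\cdots z_k^2$. Let $\rho$ be the
projection onto $\Gamma_k=F_k/\langle\langle x_k\rangle\rangle$, which is the fundamental group of the
connected sum $S_k$ of $k$ projective planes. Give $S_k$ a hyperbolic metric.

The elements $c_j=z_1^2\cdots z_j^2$, $2\leq j\leq k-2$, are represented by a multicurve $\gamma$. It cuts
$S_k$ into two Klein bottles with one hole and $k-4$ projective planes with two holes. The fundamental
groups of these pieces are the free groups of rank two
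\begin{equation}\label{eq:pieces}
\langle z_1,z_2\rangle,\qquad \langle c_j,z_{j+1}\rangle\ \ (2\leq j\leq k-3),\qquad
\langle z_{k-1},z_k\rangle .
\end{equation}

\begin{lem} There are epimorphisms $\alpha_k:F_k\to A$ and $\bar\beta_k:\Gamma_k\to B$ with the following
properties.
\begin{enumerate}
\item $\alpha_k(x_k)$ is conjugate to $(t^{-1}b^3tb^{-5})^{\pm1}$, so that $\alpha_k$ induces a map
$\bar\alpha_k:\Gamma_k\to Q$.
\item $\bar\alpha_k\times\bar\beta_k$ maps $H_1(\Gamma_k)$ onto $H_1(Q)\oplus H_1(B)$.
\item The set $(\ker\bar\alpha_k\cup\ker\bar\beta_k)-\{1\}$ crosses $\gamma$.
\end{enumerate} \end{lem}

\begin{proof} Choose non-zero integers $n_2,\dots,n_{k-2}$ whose sum is $1$. Define an epimorphism
$p:F_k\to F_4$ by
\[ z_1\mapsto y_1,\qquad z_j\mapsto y_2^{n_j}\ \ (2\leq j\leq k-2),\qquad z_{k-1}\mapsto y_3,\qquad
z_k\mapsto y_4. \]
Then $p(x_k)=x$, so $p$ induces $\bar p:\Gamma_k\to\Gamma_4$. Put $\bar\beta_k=\bar\beta\bar p$.

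By Lemma 3.3(3), $\beta(y_1)$ and $\beta(y_2)$ freely generate a free group, and so do $\beta(y_3)$ and
$\beta(y_4)$. It follows that each group in \eqref{eq:pieces} has non-abelian image under $\bar\beta_k$.
Since it is free of rank two, it is mapped injectively. Thus these groups act freely on the Cayley tree of
$B$. Moreover $\bar p$ maps them isomorphically onto subgroups $H_1,\dots,H_{k-2}$ of $\Gamma_4$. These are
free, and so have infinite index.

Let $\mathcal E$ be the set of non-trivial elements of $\Gamma_4$ whose images under $\bar\alpha$ are
elliptic on the Bass--Serre tree of $Q$. By Lemmas 3.3(4) and 2.2 it crosses $\gamma_0$. By Lemma 2.3 it
crosses both laminations of a homologically trivial pseudo-Anosov homeomorphism $h_0$ of $S_4$. The axes of
the elements of $H_i$ lie within a bounded distance of an orbit of $H_i$. So by parts (2) and (3) of
Lemma 2.1 there is a $j$ such that $h_0^j(\mathcal E)$ is disjoint from every $H_i$. Put $h=h_0^{-j}$. Then
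each $H_i$ acts freely on the tree of $Q$ by way of $\bar\alpha h$.

After an isotopy the homeomorphism $h$ preserves a disk. So the automorphism $h$ lifts to an automorphism
$\tilde h$ of $F_4$ which takes $x$ to a conjugate of $x^{\pm1}$. Put $\alpha_k=\alpha\tilde hp$. Property
(1) follows from Lemma 3.3(2). Property (2) follows from Lemma 3.3(1), since $p$ is onto and $h$ acts
trivially on $H_1(\Gamma_4)$. The groups \eqref{eq:pieces} act freely on the tree of $Q$ and on the tree of
$B$, so (3) follows by applying Lemma 2.2 to each tree. \end{proof}

\begin{proof}[Proof of Theorem 1.2] Let $\mathcal K$ be the set in Lemma 5.1(3). By Lemma 2.3 there is a
homologically trivial pseudo-Anosov homeomorphism $\psi$ of $S_k$ such that $\mathcal K$ crosses both of its
laminations $\lambda^\pm$. For $m\geq1$ define
\[ \varphi^{(m)}=\varphi_1\times\varphi_2:F_k\to A\times B,\qquad \varphi_1=\alpha_k,\quad
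\varphi_2=\bar\beta_k\psi^m\rho . \]

We first show that $\varphi^{(m)}$ is onto. Let $G=F_k/\ker\varphi_1\ker\varphi_2$. Since
$x_k\in\ker\varphi_2$, the group $G$ is the pushout of $\bar\alpha_k$ and $\bar\beta_k\psi^m$. In particular
it is a quotient of $Q$. Since $\psi$ acts trivially on homology, Lemma 5.1(2) shows that $G$ is perfect. By
Lemma 3.2 it is trivial. Hence $\varphi_1(\ker\varphi_2)=A$ and $\varphi_2(\ker\varphi_1)=B$. So the image of
$\varphi^{(m)}$ contains $A\times1$ and $1\times B$.

Next we estimate the distance. Take $R$ from Theorem 1.4, and let $\mathcal P^\pm$ be the set of elements of
$\Gamma_k$ which $R$-follow $\lambda^\pm$. By Lemma 2.1(1) we can write
$\Gamma_k-\{1\}=\mathcal N^+\cup\mathcal N^-$, where $\mathcal N^\pm$ crosses $\lambda^\pm$. We may enlarge both
sets to contain $\mathcal K$. By Lemma 2.1(2) there is an $N\geq1$, independent of $m$, such that
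\begin{equation}\label{eq:N}
\psi^{j}(\mathcal N^-)\subset\mathcal P^+\quad\text{and}\quad
\psi^{-j}(\mathcal N^+)\subset\mathcal P^-\qquad\text{for all } j\geq N.
\end{equation}
Call $g\in F_k$ {\it $i$-positive} if $\psi^j\rho(g)\in\mathcal P^+$ for all $j\geq i$.

Suppose that $g$ and $g'$ are non-trivial elements of a proper free factor and that $g$ is $i$-positive. We
claim that $g'$ is $(i+2N)$-positive. By Lemma 4.1, $\psi^{i+N}\rho(g')$ is non-trivial. If it lay in
$\mathcal N^+$, then \eqref{eq:N} would give $\psi^i\rho(g')\in\mathcal P^-$. Since
$\psi^i\rho(g)\in\mathcal P^+$, this would contradict Theorem 1.4 for the epimorphism $\psi^i\rho$. So it lies
in $\mathcal N^-$, and the claim follows from \eqref{eq:N}.

Let $d=d(\varphi^{(m)})$. There are non-trivial elements $g_0,\dots,g_d$, with $g_0\in\ker\varphi_1$ and
$g_d\in\ker\varphi_2$, such that any two consecutive ones lie in a common proper free factor. By Lemma 4.1
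their images under $\rho$ are non-trivial. So $\rho(g_0)\in\mathcal K$, and $g_0$ is $N$-positive. By the
claim, $g_d$ is $(2d+1)N$-positive.

On the other hand $\psi^m\rho(g_d)\in\mathcal K$, so $\psi^{m-N}\rho(g_d)\in\mathcal P^-$. By Theorem 1.4 this
element is not also in $\mathcal P^+$. Therefore $m-N<(2d+1)N$. That is,
\[ d(\varphi^{(m)})>\frac{m}{2N}-1, \]
which tends to infinity with $m$. \end{proof}

\begin{proof}[Proof of Corollary 1.3] By Theorem 1.2 and Lemma 3.1, infinitely many equivalence classes have
distance at least two. Distance at least two means that no proper free factor meets both kernels non-trivially.
This is the first assertion. The standard epimorphism has distance one, so the case $k=4$ gives (1). Nielsen
equivalent generating tuples define equivalent epimorphisms. A trivial entry would give a cyclic free factor
contained in both kernels. This gives (2). \end{proof}

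\end{document}
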